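\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\mc}{\mathcal}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ob}{\overline{\Omega}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Anisotropic Systems in Two Dimensions]{Inverse Boundary Problems for Anisotropic Systems in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Calder\'on problem for planar elliptic systems whose principal part carries several conformal structures. For every real-analytic system of $m$ equations with simple characteristics we find a gauge invariance consisting of $m$ independent diffeomorphisms. Uniqueness up to one diffeomorphism therefore fails whenever $m\geq2$. Under a pseudoconvexity condition, valid near constant coefficients, this gauge is locally the only obstruction. In anisotropic planar elasticity rigid rotations remove the gauge, and all six moduli are locally determined near any smooth pseudoconvex tensor. Global uniqueness is false: we give explicit smooth inclusions that are invisible in a homogeneous isotropic body. Finally, for first order systems with a given pseudoconvex principal part, the Cauchy data determine zeroth order terms of any size up to gauge.
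\end{abstract}
\maketitle

\section*{Introduction}

The uniqueness theorems of Albin, Guillarmou, Tzou and Uhlmann \cite{AGTU} concern systems whose principal part is known and defines a single conformal structure. A general elliptic system in the plane defines several conformal structures, and in applications they are unknown. Anisotropic elasticity is the main example. This paper treats such systems and proves that:\\
1) their boundary data have a gauge invariance larger than the diffeomorphism group, and under a convexity condition they locally determine the system up to this gauge;\\
2) the inverse problem of anisotropic planar elasticity has a negative answer in general, and a positive one near a homogeneous medium exactly when its characteristic roots are simple;\\
3) the zeroth order terms of a first order system are determined up to gauge, for any number of conformal structures satisfying the convexity condition.

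Throughout, $\Omega\subset\rr^2$ is a bounded domain with smooth boundary. It is simply connected whenever second order systems are discussed. Smooth and analytic coefficients are given on a neighbourhood of $\Ob$, and a dot denotes the bilinear Euclidean product.

\subsection{Anisotropic systems of second order}
A \emph{tensor} is a bounded measurable field $C$ of symmetric endomorphisms of $\rr^{m\times2}$ such that $\int_\Omega C\nabla u\cdot\nabla u\geq c\|\nabla u\|_{L^2}^2$ on $H^1_0(\Omega,\rr^m)$, for some $c>0$. Its Dirichlet-to-Neumann map is
\[
\Lambda_C:u|_{\pl\Omega}\longmapsto (C\nabla u)\mathbf n|_{\pl\Omega},\qquad \dv(C\nabla u)=0,\quad u\in H^1(\Omega,\rr^m),
\]
where $\mathbf n$ is the outer normal. If a diffeomorphism $\Phi$ of $\Ob$ is the identity on $\pl\Omega$, changing variables in the energy gives a tensor $\Phi^*C$ with the same map. For $m=1$ there is no other ambiguity \cite{Syl,Nach,ALP}.

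Write $(C\nabla u)_i=\sum_jC^{ij}\pl_ju$ with $m\times m$ blocks $C^{ij}$. The \emph{roots} of a continuous tensor are the $2m$ zeros $p$ of
\[
\det\big(C^{11}+p(C^{12}+C^{21})+p^2C^{22}\big).
\]
They are not real. If they are simple at each point of $\Ob$, we label them so that $\im p_k>0$ and $p_{m+k}=\bar p_k$ for $k\leq m$. The vector fields
\[
X_k=\pl_2-p_k\pl_1
\]
are then the Cauchy--Riemann operators of $m$ conformal structures and of their conjugates.

Our uniqueness statements use the following condition. Let $p_1,\dots,p_N$ be smooth functions which are non-real and pairwise distinct at each point of a neighbourhood $U$ of $\Ob$. Each pair $(k,l)$, including $k=l$, makes $U\times U$ a complex surface whose $(0,1)$ vectors are $V=(aX_k(x),bX_l(y))$, $a,b\in\cc$. Let $L_{kl}\rho(V)$ be the corresponding Levi form of a function $\rho$. We call the family $(p_k)$ \emph{pseudoconvex} if there are such a $U$, a smooth function $\rho$ on $U\times U$ and $c>0$ with
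\begin{equation}\label{pc}
\begin{gathered}
c|x-y|^2\leq\rho(x,y)\leq c^{-1}|x-y|^2,\\
L_{kl}\rho(V)\geq c\,|aX_k(x)-bX_l(y)|^2+c\,|x-y|^2(|a|^2+|b|^2)
\end{gathered}
\end{equation}
for all $k,l,a,b$. A smooth tensor is pseudoconvex if its roots are simple and form a pseudoconvex family. By Lemma \ref{weight}, the condition is open in $C^2$ and holds for constant families on every $\Omega$. By scaling, it holds for any smooth family on a small enough disc.

\begin{theorem}\label{main}
Let $C$ be a real-analytic tensor with simple roots. Consider $m$-tuples $\phi=(\phi_1,\dots,\phi_m)$ of $C^1$ diffeomorphisms of $\Ob$ which are the identity on $\pl\Omega$.

\emph{(i)} To each $\phi$ close enough to the identity in $C^1$ there corresponds a tensor $C_\phi$, given by \eqref{Aphi}, such that
\[
\Lambda_{C_\phi}=\Lambda_C
\]
and the $k$-th conformal structure of $C_\phi$ is the pull-back by $\phi_k$ of that of $C$. The tensor $C_\phi$ is smooth if $\phi$ is, and equals $C$ on any open set where all $\phi_k$ are the identity. It has the form $\Phi^*C$ with $\Phi|_{\pl\Omega}={\rm Id}$ if and only if $\phi_1=\dots=\phi_m$.

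\emph{(ii)} If $C$ is pseudoconvex, there is $\eps>0$ such that every tensor $\widetilde C$ with $\|\widetilde C-C\|_{H^7(\Omega)}<\eps$ and $\Lambda_{\widetilde C}=\Lambda_C$ is one of the $C_\phi$.
\end{theorem}

Part (i) is evident for $m$ uncoupled equations. The point is that it survives arbitrary analytic coupling. We show that the system is the restriction to a surface of an integrable system in $2m$ variables, and that the surface can be moved while its boundary stays fixed. This can be viewed as a continuous counterpart of the star--triangle moves of planar networks \cite{CIM}. In part (ii), $\widetilde C$ need not be analytic, and nothing is assumed about its boundary values.

\subsection{Planar elasticity}
An \emph{elasticity tensor} is a tensor with $m=2$ which vanishes on antisymmetric matrices and is uniformly positive on symmetric ones. It has six independent moduli. The rotation $(-x_2,x_1)$ is a solution for every such tensor, so this class has no diffeomorphism gauge. The same solution removes the gauge of Theorem \ref{main}, and analyticity is no longer needed.

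\begin{theorem}\label{elast}
Let $C$ be a smooth pseudoconvex elasticity tensor. There is $\eps>0$ such that, if $C_1,C_2$ are elasticity tensors with $\|C_j-C\|_{H^7(\Omega)}<\eps$ and $\Lambda_{C_1}=\Lambda_{C_2}$, then $C_1=C_2$.
\end{theorem}

Global uniqueness fails for a different reason. Let $(r,\theta)$ be polar coordinates, and let $e_{rr},e_{r\theta},e_{\theta\theta}$ be the components of the symmetric part of $\nabla u$ in the orthonormal polar frame.

\begin{theorem}\label{invis}
Suppose that $\Omega$ contains the disc $\{r<R\}$. Let $\kappa,\mu>0$, and let $\mu_1(r),\mu_2(r)$ be bounded measurable positive functions, equal to $\mu$ for $r\geq R$, with
\begin{equation}\label{LC}
\Big(\frac1\kappa+\frac1{\mu_1}\Big)\Big(\frac1\kappa+\frac1{\mu_2}\Big)=\Big(\frac1\kappa+\frac1{\mu}\Big)^2 .
\end{equation}
Then the elasticity tensor defined by
\[
C\nabla u\cdot\nabla u=\kappa(e_{rr}+e_{\theta\theta})^2+\mu_1(e_{rr}-e_{\theta\theta})^2+4\mu_2e_{r\theta}^2
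\]
has the same Dirichlet-to-Neumann map as the homogeneous isotropic tensor with bulk modulus $\kappa$ and shear modulus $\mu$.
\end{theorem}

For instance, $\mu_1-\mu$ can be any small function in $C_c^\infty(0,R)$. Proposition \ref{invis2} gives a larger family, without rotational symmetry, which includes real-analytic tensors on the closed disc. The two theorems settle the local problem at all homogeneous media.

\begin{cor}\label{dich}
Let $C$ be a constant elasticity tensor. The Dirichlet-to-Neumann map is injective on the elasticity tensors in some $H^7$ neighbourhood of $C$ if and only if the roots of $C$ are simple.
\end{cor}

\subsection{First order systems in domains of $\cc$}
Let $p_1,\dots,p_N$ be non-real and pairwise distinct at each point. On functions with values in $\cc^{n_1}\oplus\dots\oplus\cc^{n_N}$ consider
\begin{equation}\label{P}
P=D+Q,\qquad D={\rm diag}(X_1I_{n_1},\dots,X_NI_{n_N}),
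\end{equation}
where $Q$ is any matrix function. Set $\mc C_P=\{u|_{\pl\Omega};\ u\in H^1(\Omega),\ Pu=0\}$. The next result has no smallness assumption, and $\Omega$ may be multiply connected.

\begin{theorem}\label{first}
Let $(p_k)$ be pseudoconvex and let $Q_1,Q_2$ be smooth. If $\mc C_{D+Q_1}=\mc C_{D+Q_2}$, there is a block diagonal invertible $g\in C^\infty(\Ob)$ with $g|_{\pl\Omega}={\rm Id}$ and $D+Q_2=g(D+Q_1)g^{-1}$.
\end{theorem}

The systems of $\bar\pl,\pl$ type in \cite{AGTU}, treated there with less regularity, are the case $N=2$, $p_1=i$, $p_2=-i$. Remark \ref{annulus} shows that the hypothesis on $(p_k)$ cannot simply be omitted.

\subsection{State of the art in two dimensions}
For one equation, uniqueness is due to Nachman \cite{Nach} for isotropic conductivities and, through Sylvester's reduction \cite{Syl}, holds for anisotropic ones up to diffeomorphism. Astala--P\"aiv\"arinta \cite{AP} and Astala--Lassas--P\"aiv\"arinta \cite{ALP} reached bounded measurable coefficients. Bukhgeim \cite{Bu} recovered a potential. His method was carried over to systems built on $\Delta$ or on $\bar\pl,\pl$ in \cite{NoSa,AGTU,IY1}. For first order systems with several constant characteristics there is the $\bar\pl$ method of inverse scattering, see Nachman--Ablowitz \cite{NA}, which applies to small potentials.

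For isotropic planar elasticity, Nakamura--Uhlmann \cite{NU} proved uniqueness near constants and Imanuvilov--Yamamoto \cite{IY2} proved it globally. In the anisotropic case, Ikehata \cite{Ik} related injectivity of the problem linearized at a homogeneous plate to the discriminant of the characteristic polynomial. Corollary \ref{dich} is a nonlinear form of that criterion. Non-uniqueness in anisotropic elasticity goes back to Nakamura--Tanuma \cite{NT}. We have not compared their examples with ours in detail, and we claim no novelty for Theorem \ref{invis} when $\mu_1,\mu_2$ are constant in the disc, in which case the tensor is discontinuous. We know of no earlier smooth invisible inclusion in planar elasticity. Relation \eqref{LC} is known in homogenization: it is the formula of Lurie--Cherkaev \cite{LuCh} for polycrystals of square-symmetric crystals.

In higher dimensions, recent preprints announce uniqueness for smooth metrics \cite{OA1} and for isotropic elasticity \cite{OA2,DD}. These operators again have a single characteristic cone.

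With several conformal structures, the weight of a complex geometric optics solution would have to be harmonic for all of them, which is in general impossible. We construct sums of products of solutions directly, by solving a $\bar\pl$ problem on $\Omega\times\Omega$. The argument is modelled on the approximation theorem of H\"ormander--Wermer \cite{HW}, and \eqref{pc} resembles Kendall's convex geometry \cite{Ke}. Passing to the nonlinear problem by gauge fixing and interpolation is a familiar step, see \cite{CDS,SU} and, for the Calder\'on problem, \cite{MS}. The integrable system behind Theorem \ref{main} is Darboux's system for conjugate nets \cite{Da}, whose symmetries are the commuting flows studied by Tsarev \cite{Ts}. Its role as a gauge for elliptic boundary data appears to be new.

Theorems \ref{main}(ii) and \ref{elast} are local in the coefficients. We do not know whether they hold without pseudoconvexity, and we do not describe all tensors having the boundary data of a general non-analytic one.

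\medskip
Section \ref{sec1} reduces second order systems to the form \eqref{P} and studies condition \eqref{pc}. Section \ref{sec2} contains the approximation by products and the proof of Theorem \ref{first}. The gauge is constructed in Section \ref{sec3}. Theorems \ref{main}(ii) and \ref{elast} are proved in Section \ref{sec4}, and Theorem \ref{invis} and Corollary \ref{dich} in Section \ref{sec5}. The letter $K$ denotes constants which may change from line to line.

\section{Elliptic systems and $\bar\pl$ operators}\label{sec1}

\subsection{Reduction to first order}
We use Stroh's reduction \cite{St}. Since $\Omega$ is simply connected, $\dv(C\nabla u)=0$ if and only if there is $v$ with $\pl_2v=(C\nabla u)_1$ and $\pl_1v=-(C\nabla u)_2$. The block $T=C^{22}$ is positive definite, and for $w=(u,v)$ these equations read
\begin{equation}\label{stroh}
\pl_2w=A\,\pl_1w,\qquad A=\begin{pmatrix}-T^{-1}C^{21}&-T^{-1}\\ C^{11}-C^{12}T^{-1}C^{21}&-C^{12}T^{-1}\end{pmatrix}.
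\end{equation}
The eigenvalues of $A$ are the roots of $C$. With $J=\left(\begin{smallmatrix}0&I\\ I&0\end{smallmatrix}\right)$, the symmetry of $C$ is equivalent to that of $JA$. Formula \eqref{stroh} can be inverted, so every real matrix field $A'$ uniformly close to $A$ with $JA'$ symmetric comes from a unique tensor close to $C$. When the roots are simple, $\Pi_k$ denotes the spectral projector of $A$ for $p_k$.

The tangential derivative of $v$ on $\pl\Omega$ is $(C\nabla u)\mathbf n$. Hence two tensors have the same Dirichlet-to-Neumann map if and only if the $H^1$ solutions of their systems \eqref{stroh} have the same boundary values.

\begin{lemma}\label{ident}
If $\Lambda_{C_1}=\Lambda_{C_2}$, then $\int_\Omega\tr\big((A_1-A_2)WV^t\big)=0$ for all $W,V\in L^2(\Omega,\cc^{2m})$ with
\begin{equation}\label{WV}
\pl_2W=\pl_1(A_1W),\qquad \pl_2V=\pl_1(A_2^tV).
\end{equation}
\end{lemma}
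\begin{proof}
We can write $W=\pl_1w$ and $V=J\pl_1w'$, where $w$ and $w'$ solve \eqref{stroh} for $A_1$ and $A_2$. Then
\[
\int_\Omega\big(\pl_2w\cdot J\pl_1w'-\pl_1w\cdot J\pl_2w'\big)=\int_\Omega(A_1-A_2)W\cdot V .
\]
The left side depends only on boundary values. So we may replace $w$ there by a solution for $A_2$, and then the integrand vanishes.
\end{proof}

\subsection{Solvability}
If $p\in C^2$ is non-real near $\Ob$, then $X=\pl_2-p\pl_1$ has an isothermal coordinate: a $C^2$ diffeomorphism $z$ from a neighbourhood of $\Ob$ onto a planar domain with $Xz=0$. It is smooth or analytic when $p$ is. The bounds for $Dz$ and $(Dz)^{-1}$ are locally uniform in $p$ \cite[Ch.~15]{AIM}. In this coordinate $X$ is a non-vanishing multiple of $\pl_{\bar z}$.

We use H\"ormander's theorem in the following form \cite[Lemma 4.4.1]{Ho}.

\smallskip\noindent
(H) \emph{Let $G\subset\cc^n$ be open and pseudoconvex, and let the complex Hessian of $\varphi\in C^2(G)$ be at least $\tau>0$. For $q\geq1$, every $\bar\pl$-closed $(0,q)$-form $\alpha\in L^2(G,e^{-\varphi})$ equals $\bar\pl\beta$ with $\|\beta\|^2\leq2\tau^{-1}\|\alpha\|^2$.}
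\smallskip

Let $X,X'$ be the vector fields with roots $p,p'$. For $V=(aX(x),bX'(y))$, the Levi form of the product structure is
\begin{equation}\label{levi}
L\rho(V)=\nabla^2\rho(V,\bar V)+|a|^2\,\Gamma(x)\cdot\nabla_x\rho+|b|^2\,\Gamma'(y)\cdot\nabla_y\rho .
\end{equation}
Here the real vector $\Gamma=(\Gamma_1,\Gamma_2)$ is defined by $\Gamma_1+p\Gamma_2=-\bar Xp$, and $\Gamma'$ likewise. Indeed, both sides are real operators with the same principal part, and both annihilate constants and the two isothermal coordinates. In particular $h(x)=e^{\lambda x_2}$, with $\lambda$ large, is uniformly strictly subharmonic for all $p$ in a $C^1$ neighbourhood of a given finite family.

\begin{lemma}\label{solv}
An operator $P$ of the form \eqref{P} with smooth coefficients has a right inverse which is bounded from $H^s(\Omega)$ to $H^{s+1}(\Omega)$ for all integers $s\geq0$. Moreover $\|u\|_{H^1}\leq K\|Pu\|_{L^2}$ for $u\in H^1_0(\Omega)$.
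\end{lemma}
\begin{proof}
Let $U$ be a small neighbourhood of $\Ob$. By (H) with $n=1$, $D$ has a right inverse of norm $O(\tau^{-1/2})$ on $L^2(U,e^{-\tau h})$. For large $\tau$ a Neumann series gives one for $P$. Compose it with an extension operator and use interior regularity. The transpose $-P^t$ also has the form \eqref{P}, so duality gives $\|u\|_{L^2}\leq K\|Pu\|_{L^2}$ on $H^1_0$. Ellipticity then gives the $H^1$ bound.
\end{proof}

\subsection{Pseudoconvex families}
We need to apply the function $\rho$ of \eqref{pc} when the two factors carry slightly different structures.

\begin{lemma}\label{weight}
Let $p^0=(p^0_k)$ be pseudoconvex. After shrinking $U$, there are $\eta,K>0$ with the following property. If $p,p'$ are within $\eta$ of $p^0$ in $C^2(\overline U)$ and $\|p-p'\|_{C^1}\leq\delta$, then the Levi form of $\rho$ for any pair $(X_k,X'_l)$ satisfies
\[
L\rho(V)\geq-K\delta^2(|a|^2+|b|^2).
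\]
Pseudoconvexity is open in $C^2$, and constant families are pseudoconvex.
\end{lemma}
\begin{proof}
Take $U$ with smooth boundary and normalize $|a|^2+|b|^2=1$. Use the coordinates $x$ and $d=y-x$. Since $\rho$ vanishes to second order at $d=0$,
\[
\rho_x,\ \rho_{xx}=O(|d|^2),\qquad \rho_d,\ \rho_{xd}=O(|d|).
\]
Put $\xi=aX_k(x)$, $\omega=bX_l'(y)-aX_k(x)$ and $\gamma=|b|^2\Gamma'(y)-|a|^2\Gamma(x)$. Then \eqref{levi} becomes
\[
L\rho(V)=\rho_{dd}(\omega,\bar\omega)+2\re\rho_{xd}(\xi,\bar\omega)+\rho_{xx}(\xi,\bar\xi)+|a|^2\Gamma\cdot\rho_x+\gamma\cdot\rho_d .
\]
A superscript $0$ will denote the same quantities for $p=p'=p^0$. Let $n=|\omega^0|+|d|$. We have $\xi-\xi^0=O(\eta)$ and $\Gamma-\Gamma^0=O(\eta)$, and we claim that
\[
|\omega-\omega^0|+|\gamma-\gamma^0|\leq K(\eta n+\delta).
\]
If $k\neq l$, this holds because $X^0_k$ and $X^0_l$ are independent, so that $n$ is bounded below. If $k=l$, first replace $p'$ by $p$, at a cost $O(\delta)$. Then use that $|a-b|\leq|\omega^0|$ and that $p-p^0$ and $\Gamma-\Gamma^0$ are $O(\eta)$ in $C^1$. This proves the claim.

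By \eqref{pc}, with a smaller $c$, it follows that
\[
L\rho(V)\geq cn^2-K(\eta n+\delta)(n+\delta)\geq\tfrac c2n^2-K\delta^2
\]
for small $\eta$. This is the first assertion, and the case $\delta=0$ gives openness.

For constant roots $\Gamma=0$. Take $\rho=|d|^2/g(x)$ with $g=R^2-|x|^2$ and $R$ large. Then
\[
L\rho(V)=\frac2g\Big|\omega-\frac{\xi\cdot\nabla g}{g}\,d\Big|^2+\frac{2|d|^2|\xi|^2}{g^2}\geq c\big(|\omega|^2+|d|^2|\xi|^2\big),
\]
which implies \eqref{pc}.
\end{proof}

\section{Identification for first order systems}\label{sec2}

\subsection{Products of solutions}
Let $P=D+Q$ and $P'=D'+Q'$ have the form \eqref{P}, with roots $p,p'$ and the same block sizes. For a square matrix function $F$ with blocks $F_{kl}$, put
\begin{equation}\label{L}
(\mc LF)_k=X_kF_{kk}+\big(QF+F(Q')^t\big)_{kk},\qquad k=1,\dots,N .
\end{equation}
If $D=D'$, $Pu=0$ and $P'v=0$, then $\mc L(uv^t)=0$. We show that this is the only constraint on sums of such products. When $D\neq D'$ the same holds up to an error proportional to $D-D'$.

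\begin{prop}\label{dens}
Fix a pseudoconvex family $p^0$, the block sizes, and $M>0$. There are $\eta,K>0$ such that the following holds, with norms taken on $\Ob$. Suppose that $p,p'$ are within $\eta$ of $p^0$ in $C^2$, that $\|Q\|_{C^1},\|Q'\|_{C^1}\leq M$, and that $0<\delta\leq\eta$ and $F$ satisfy
\[
\|p-p'\|_{C^1}\leq\delta,\qquad\|F\|_{C^2}\leq1,\qquad\|\mc LF\|_{L^\infty}\leq\delta .
\]
Then there are finitely many $u_j,v_j\in H^1(\Omega)$ with $Pu_j=0$, $P'v_j=0$ and
\[
\Big\|F-\sum_ju_jv_j^t\Big\|_{L^2(\Omega)}\leq K\delta .
\]
\end{prop}
\begin{proof}
Extend $p-p^0$, $p'-p^0$, $Q$, $Q'$ and $F$ by a fixed linear extension operator. Let $\Omega_\delta$ be the $\delta$-neighbourhood of $\Omega$. As $\mc LF$ is bounded in $C^1$, it is $O(\delta)$ on $\Omega_\delta$. On matrix functions $H(x,y)$ on $\Omega_\delta\times\Omega_\delta$, let $P_x$ act on the columns in the variable $x$ and $P'_y$ on the rows in the variable $y$. These operators commute. Hence
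\[
\mc D_0H=(P_xH,P_y'H),\qquad\mc D_1(\alpha_1,\alpha_2)=P_y'\alpha_1-P_x\alpha_2
\]
satisfy $\mc D_1\mc D_0=0$. All constants below are independent of $\delta$.

\emph{Step 1: an approximate solution.} Let $H_{kl}(x,y)=F_{kl}(x)+G_{kl}(x)(y-x)$, where $G_{kl}(x)$ is the matrix-valued linear form on $\cc^2$ defined by
\[
G_{kl}(X_l)=-(F(Q')^t)_{kl},\qquad G_{kl}(X_k)=(PF)_{kl}\ \text{ if }k\neq l,\qquad G_{kk}(\bar X_k)=0 .
\]
These forms are bounded in $C^1$. At $y=x$ we have
\[
(P_xH)_{kl}=(PF)_{kl}-G_{kl}(X_k),\qquad (P'_yH)_{kl}=G_{kl}(X_l'-X_l).
\]
The first expression is $0$ for $k\neq l$ and $(\mc LF)_k$ for $k=l$. The second is $O(\delta)$. Therefore
\begin{equation}\label{err}
|\mc D_0H|\leq K(\delta+|x-y|).
\end{equation}

\emph{Step 2: solving the product system.} Let $\|\cdot\|$ be the norm of $L^2(\Omega_\delta\times\Omega_\delta,e^{-\varphi})$, where
\[
\varphi=\delta^{-2}\rho(x,y)+\tau\big(h(x)+h(y)\big).
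\]
By Lemma \ref{weight}, for large $\tau$ the Levi form of $\varphi$ is at least $c\tau$ for every pair $(X_k,X_l')$. Write $\mc D_j=D_j+\mc V_j$, where $D_j$ is obtained by setting $Q=Q'=0$. The operators $\mc V_j$ are bounded uniformly in $\tau$.

On each entry of the block $(k,l)$, the complex $(D_0,D_1)$ is the Dolbeault complex in the isothermal coordinates of $X_k$ and $X'_l$, up to multipliers which are bounded above and below. The domain is a product of planar sets, so it is pseudoconvex. By (H), the equations $D_1\alpha'=\beta$, and $D_0Y=\alpha$ when $D_1\alpha=0$, can be solved with constant $K\tau^{-1/2}$.

Now suppose $\mc D_1\alpha=0$. Solve $D_1\alpha'=-\mc V_1\alpha=D_1\alpha$, and then $D_0Y=\alpha-\alpha'$. This gives $\|\alpha'\|+\|Y\|\leq K\tau^{-1/2}\|\alpha\|$. The remainder
\[
\alpha-\mc D_0Y=\alpha'-\mc V_0Y
\]
is again annihilated by $\mc D_1$. Fix $\tau$ so large that its norm is at most $\frac12\|\alpha\|$. By iteration, every $\alpha$ with $\mc D_1\alpha=0$ equals $\mc D_0Y$ with $\|Y\|\leq K\|\alpha\|$.

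Apply this to $\alpha=\mc D_0H$. By \eqref{err} and \eqref{pc}, we obtain $Y$ with $\mc D_0(H-Y)=0$ and
\[
\|Y\|^2\leq K\int_{\rr^2}(\delta+|y|)^2e^{-c|y|^2/\delta^2}dy\leq K\delta^4 .
\]

\emph{Step 3: restriction to the diagonal.} For $x\in\Omega$ let $B_x\subset\Omega_\delta\times\Omega_\delta$ be the ball of radius $\delta$ about $(x,x)$. The weight $\varphi$ is bounded on $B_x$. The operator $\mc D_0$ has injective symbol, so the interior $W^{1,q}$ estimate with $q>4$ gives, after rescaling,
\begin{equation}\label{mean}
|Y(x,x)|^2\leq K\delta^{-4}\int_{B_x}|Y|^2+K\delta^2\sup_{B_x}|\mc D_0Y|^2 .
\end{equation}
A given point belongs to $B_x$ only for $x$ in a set of area $O(\delta^2)$. Integrating in $x$, we find
\[
\int_\Omega|Y(x,x)|^2dx\leq K\delta^{-2}\|Y\|^2+K\delta^4\leq K\delta^2 .
\]
So the restriction of $H-Y$ to the diagonal is within $K\delta$ of $F$ in $L^2(\Omega)$.

Finally let $(u_j)$ be an orthonormal basis of the kernel of $P$ in $L^2(\Omega_\delta)$. Since $P_x(H-Y)=0$, we have $H-Y=\sum_ju_j(x)v_j(y)^t$ in $L^2$. Since $P_y'(H-Y)=0$, the coefficients satisfy $P'v_j=0$. By \eqref{mean}, applied to the tails of the series, it converges uniformly on the diagonal over $\Omega$. A partial sum has the required property.
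\end{proof}

\subsection{Identifying the potential}
\begin{proof}[Proof of Theorem \ref{first}]
Put $f=Q_1-Q_2$, $P=D+Q_1$ and $P'=-(D+Q_2)^t$. For this pair,
\[
(\mc LF)_k=(X_k+\dv X_k)F_{kk}+(Q_1F-FQ_2)_{kk}.
\]
Let $Pu=0$ and $P'v=0$. There is $\tilde u$ with the boundary values of $u$ and $(D+Q_2)\tilde u=0$. Pairing $(D+Q_2)(\tilde u-u)=fu$ with $v$ gives $\int_\Omega\tr(fuv^t)=0$. Since $D=D'$, we may let $\delta\to0$ in Proposition \ref{dens}. Thus $\int_\Omega\tr(fF)=0$ for all $F\in C^\infty(\Ob)$ with $\mc LF=0$.

On block diagonal matrices $\mc L$ has the form \eqref{P}. Let $\mc R$ be its right inverse from Lemma \ref{solv}. For arbitrary $F\in C^\infty(\Ob)$ we get
\[
\int_\Omega\tr(fF)=\int_\Omega\tr(f\mc R\mc LF)=\int_\Omega\tr(c\,\mc LF),
\]
where $c\in L^2(\Omega)$ is block diagonal and independent of $F$. If $f$ and $c$ are extended by zero, this says that
\[
f=-Dc+cQ_1-Q_2c
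\]
in a neighbourhood of $\Ob$. By ellipticity the extended $c$ lies in $H^1$, so $c\in H^1_0(\Omega)$. Regularity for the Dirichlet problem of $\bar X_kX_k$ then shows that $c\in C^\infty(\Ob)$.

The matrix $g={\rm Id}-c$ satisfies $Dg=gQ_1-Q_2g$, which means $(D+Q_2)g=g(D+Q_1)$. Its blocks obey $X_k\det g_k=(\tr f_{kk})\det g_k$. So $\det g_k$ is an exponential times a function holomorphic for $X_k$. It equals $1$ on $\pl\Omega$, and by the argument principle it has no zeros.
\end{proof}

\begin{rem}\label{annulus}
On the annulus $1<r<3$, let $X_1$ and $X_2$ annihilate $z=re^{i\theta}$ and $z_2=e^{2\pi ir}z$. Their roots are distinct at each point. Consider the system $\pl_{\bar z}u_1=qu_2$, $X_2u_2=0$, where $q=e^{i\theta}(\chi(r)-\chi(r-1))$ and $0\neq\chi\in C_c^\infty(1,2)$. For $u_2=z_2^n$, $n\in\mathbb Z$, the first equation has the compactly supported solution
\[
u_1=2z^n\int_1^r(\chi(s)-\chi(s-1))e^{2\pi ins}ds .
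\]
By Laurent expansion the Cauchy data are those of $q=0$. No diagonal gauge relates the two systems.
\end{rem}

\section{The gauge of a second order system}\label{sec3}

In this section $C$ is real-analytic with simple roots on a simply connected neighbourhood $U$ of $\Ob$, and $N=2m$. We use two classical facts about elliptic systems with analytic coefficients. First, all solutions on $U$ extend holomorphically to one fixed complex neighbourhood of $\Ob$ \cite{MN}. Second, if $\Omega'\Subset U$ is smooth and simply connected, solutions on $U$ are dense in the space of $H^1(\Omega')$ solutions (the Runge property \cite{Ma}).

\subsection{Extension to $2m$ variables}
Choose analytic isothermal coordinates $z_k$ for $X_k$, with $z_{m+k}=\bar z_k$, and let
\[
Z=(z_1,\dots,z_N):U\to\cc^N.
\]
We also write $z_k$ for the coordinates of $\cc^N$. On $U$ we have $dz_k=(\pl_1z_k)(dx_1+p_kdx_2)$ with $\pl_1z_k\neq0$. Hence $dz_k\wedge dz_l\neq0$ for $k\neq l$.

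Since $JA$ is symmetric, we can choose analytic eigenvectors $r_k$ of $A$ with $r_k\cdot Jr_l=\delta_{kl}$ and $r_{m+k}=\bar r_k$. Then $dr_k$ has no component along $r_k$. So there are unique functions $b_{kl}$, with $b_{kk}=0$, such that
\begin{equation}\label{req}
dr_k\wedge dz_k=\sum_lb_{lk}\,r_l\,dz_l\wedge dz_k .
\end{equation}
A function $w$ solves \eqref{stroh} if and only if $dw=\sum_k\psi_kr_k\,dz_k$ for some scalar functions $\psi_k$. This form is closed precisely when
\begin{equation}\label{psieq}
d\psi_k\wedge dz_k=\sum_lb_{kl}\,\psi_l\,dz_l\wedge dz_k .
\end{equation}

Let $\Sigma$ be the complexification of $Z(U)$ near one of its points. It is a complex surface, and a graph over each coordinate plane $(z_k,z_l)$.

\begin{lemma}\label{uniq}
Let $(g_\alpha)$ be finitely many holomorphic functions near $\Sigma$ which vanish on $\Sigma$. Suppose that, for each $\alpha$, all but at most two of the derivatives $\pl_{z_j}g_\alpha$ lie in the ideal generated by the family. Then all $g_\alpha$ vanish near $\Sigma$.
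\end{lemma}
\begin{proof}
Each $g_\alpha$ is recovered by integrating these derivatives from $\Sigma$, with the two exceptional coordinates fixed. So if all members of the family vanish to order $n$ on $\Sigma$, they vanish to order $n+1$.
\end{proof}

\begin{prop}\label{darboux}
There are holomorphic functions $\beta_{kl}$ near $Z(\Ob)$, with $\beta_{kk}=0$ and $\beta_{kl}\circ Z=b_{kl}$, which solve Darboux's equations
\begin{equation}\label{D}
\pl_{z_j}\beta_{kl}=\beta_{kj}\beta_{jl}\qquad(j,k,l\text{ distinct}).
\end{equation}
There is a neighbourhood $\mc W$ of $Z(\Ob)$ such that every solution $\psi$ of \eqref{psieq} on $U$ equals $\hat\psi\circ Z$ near $\Ob$, where $\hat\psi$ is holomorphic on $\mc W$ and
\begin{equation}\label{lin}
\pl_{z_l}\hat\psi_k=\beta_{kl}\hat\psi_l\qquad(l\neq k).
\end{equation}
The germs of $\beta$ and $\hat\psi$ along $Z(\Ob)$ are unique.
\end{prop}
\begin{proof}
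Uniqueness follows by applying Lemma \ref{uniq} to the difference of two solutions. By uniqueness and compactness, it suffices to prove existence near one point, in a neighbourhood independent of $\psi$.

Equations \eqref{D} and \eqref{lin} express the vanishing of the forms
\[
\Theta_{kl}=\Big(d\beta_{kl}-\sum_j\beta_{kj}\beta_{jl}\,dz_j\Big)\wedge dz_k\wedge dz_l,\qquad
\Theta_k=\Big(d\hat\psi_k-\sum_j\beta_{kj}\hat\psi_j\,dz_j\Big)\wedge dz_k .
\]
For arbitrary functions $\beta$ and $\hat\psi$ we have
\begin{align*}
d\Theta_{kl}&\equiv-\sum_{i,j}\big(\beta_{ki}\beta_{ij}\beta_{jl}+\beta_{kj}\beta_{ji}\beta_{il}\big)\,dz_i\wedge dz_j\wedge dz_k\wedge dz_l=0,\\
d\Theta_{k}&\equiv-\sum_{i,j}\big(\beta_{ki}\beta_{ij}\hat\psi_j+\beta_{kj}\beta_{ji}\hat\psi_i\big)\,dz_i\wedge dz_j\wedge dz_k=0 .
\end{align*}
The first congruence is modulo the algebraic ideal generated by the $\Theta_{ij}$, and the second is modulo that generated by the $\Theta_{ij}$ and $\Theta_i$. The sums vanish because their coefficients are symmetric in $i,j$.

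Choose holomorphic coordinates $t_1,\dots,t_N$ with $\Sigma=\{t_3=\dots=t_N=0\}$ and $(t_1,t_2)=(x_1,x_2)$ on $\Sigma$. Let $\Sigma_j=\{t_{j+1}=\dots=t_N=0\}$. We extend $\beta$ from $\Sigma_{j-1}$ to $\Sigma_j$, for $j=3,\dots,N$, so that the $\Theta_{kl}$ pull back to zero. On $\Sigma_2=\Sigma$ they vanish because they are $3$-forms.

On $\Sigma_j$ the functions $z_k,z_l,t_3,\dots,t_j$ are coordinates. Let $V_{kl}$ be the vector field $\pl/\pl t_j$ of these coordinates, and write
\[
\Theta_{kl}=\sum_{i=3}^j\theta^i_{kl}\,dt_i\wedge dz_k\wedge dz_l .
\]
The equations $\theta^j_{kl}=0$ prescribe $V_{kl}\beta_{kl}$ as a holomorphic function of $t$ and $\beta$. They form a Cauchy--Kovalevskaya system, which we solve with the data already constructed on $\Sigma_{j-1}$. For $i<j$, the coefficient of $dt_j\wedge dt_i\wedge dz_k\wedge dz_l$ in $d\Theta_{kl}$ is then $V_{kl}\theta^i_{kl}$. By the first congruence it is a linear combination of the $\theta$'s. So the $\theta$'s solve a homogeneous Cauchy--Kovalevskaya system with zero data on $\Sigma_{j-1}$, and they vanish. This constructs $\beta$.

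The same induction applies to $\hat\psi$, with the coordinates $z_k,t_2,\dots,t_j$ on $\Sigma_j$ and the expansion $\Theta_k=\sum_{i=2}^j\theta_k^i\,dt_i\wedge dz_k$. It starts because $\Theta_k$ vanishes on $\Sigma$ by \eqref{psieq}. These Cauchy problems are linear with fixed coefficients, so their domains of existence depend only on the domain of the data. That domain does not depend on $\psi$.
\end{proof}

The transpose of $\beta$ also solves \eqref{D}. Applying the proposition to each component of \eqref{req}, we extend $r_k$ to holomorphic vectors $\hat r_k$ with
\[
\pl_{z_l}\hat r_k=\beta_{lk}\hat r_l\qquad(l\neq k).
\]
We shrink $\mc W$ so that it is connected and simply connected and the $\hat r_k$ form a basis on it. They have the following three properties.

(a) \emph{Orthogonality.} The functions $g_{kl}=\hat r_k\cdot J\hat r_l$, $k\neq l$, vanish on $\Sigma$. For $j\neq k,l$ they satisfy $\pl_{z_j}g_{kl}=\beta_{jk}g_{jl}+\beta_{jl}g_{kj}$. By Lemma \ref{uniq} they vanish on $\mc W$.

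(b) \emph{Reality.} Complex conjugation, combined with the exchange of the indices $k$ and $m+k$, preserves the equations and the data. By uniqueness, $\hat r_{m+k}=\overline{\hat r_k}$ at the points near $Z(\Ob)$ where $z_{m+j}=\bar z_j$ for all $j\leq m$.

(c) \emph{Extension of solutions.} Let $w$ solve \eqref{stroh} on $U$. Then
\[
d\Big(\sum_k\hat\psi_k\hat r_k\,dz_k\Big)=\sum_{k\neq l}\big(\beta_{kl}\hat\psi_l\hat r_k+\beta_{lk}\hat\psi_k\hat r_l\big)\,dz_l\wedge dz_k=0 .
\]
So $w=\hat w\circ Z$ on $\Ob$, where $\hat w$ is holomorphic on $\mc W$ and $\pl_{z_k}\hat w=\hat\psi_k\hat r_k$.

\subsection{Moving the surface}
Given $\phi$ as in Theorem \ref{main}, put $\phi_{m+k}=\phi_k$, $z_k^\phi=z_k\circ\phi_k$ and $Z^\phi=(z_1^\phi,\dots,z_N^\phi)$. If $\phi$ is near the identity, $Z^\phi$ maps $\Ob$ into $\mc W$. We define a matrix field $A_\phi$ by its eigenvectors and eigenvalues:
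\begin{equation}\label{Aphi}
A_\phi\,\hat r_k(Z^\phi)=\frac{\pl_2z_k^\phi}{\pl_1z_k^\phi}\;\hat r_k(Z^\phi),\qquad k=1,\dots,N .
\end{equation}
It is uniformly close to $A$. It is real by (b), and $JA_\phi$ is symmetric by (a). We let $C_\phi$ be the tensor which corresponds to it through \eqref{stroh}.

\begin{proof}[Proof of Theorem \ref{main}\,(i)]
Let $w$ solve \eqref{stroh} on $U$. By (c),
\[
d(\hat w\circ Z^\phi)=\sum_k\hat\psi_k(Z^\phi)\,\hat r_k(Z^\phi)\,dz_k^\phi ,
\]
so $\hat w\circ Z^\phi$ solves \eqref{stroh} for $A_\phi$. It agrees with $w$ on $\pl\Omega$, because $Z^\phi=Z$ there. Thus $\Lambda_{C_\phi}$ and $\Lambda_C$ agree on the traces of solutions on $U$. These traces are dense by the Runge property, so $\Lambda_{C_\phi}=\Lambda_C$.

The statements on conformal structures, smoothness and support can be read off from \eqref{Aphi}. If all $\phi_k$ equal $\Phi$, then $Z^\phi=Z\circ\Phi$. The system for $A_\phi$ is then the pull-back of \eqref{stroh}, and $C_\phi=\Phi^*C$.

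Conversely, suppose that $C_\phi=\Phi^*C$ with $\Phi|_{\pl\Omega}={\rm Id}$. Comparing roots gives a permutation $\pi$ such that $z_k\circ\phi_k\circ\Phi^{-1}$ is annihilated by $X_{\pi(k)}$. This function has the boundary values of $z_k$, so $\phi_k\circ\Phi^{-1}$ is determined by $k$ and $\pi(k)$. Hence all the maps $\phi_k\circ\phi_l^{-1}$ belong to a finite set depending only on $C$. If $\phi$ is close enough to the identity, each of them is the identity.
\end{proof}

\section{Identification of the leading coefficients}\label{sec4}

\subsection{A quadratic estimate}
For $A$ with simple eigenvalues and a matrix function $F$, set
\[
(\mc L_AF)_k=\tr\Pi_k\big(\pl_2F-\pl_1(FA)-(\pl_1A)F\big).
\]
Since $\Pi_kA=A\Pi_k=p_k\Pi_k$, any two vector functions $W,V$ satisfy
\begin{equation}\label{leib}
\big(\mc L_A(WV^t)\big)_k=V\cdot\Pi_k\big(\pl_2W-\pl_1(AW)\big)+\big(\pl_2V-\pl_1(A^tV)\big)\cdot\Pi_kW .
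\end{equation}

\begin{prop}\label{key}
Let $C$ be a smooth pseudoconvex tensor and $M>0$. There is $\eps>0$ with the following property. Let $\|C_j-C\|_{H^7}<\eps$ for $j=1,2$, let $\Lambda_{C_1}=\Lambda_{C_2}$, and put $f=A_1-A_2$. If some matrix function $F$ satisfies
\begin{equation}\label{test}
\mc L_{A_1}F=0,\qquad\tr(fF)=|f|^2,\qquad\|F\|_{H^4}\leq M\|f\|_{H^4},
\end{equation}
then $C_1=C_2$.
\end{prop}
\begin{proof}
Let $R_j$ be the matrix of eigenvectors of $A_j$ obtained by applying its spectral projectors to a fixed smooth eigenbasis of $A$. The substitutions $W=R_1u$ and $V=(R_2^t)^{-1}v$ turn \eqref{WV} into systems $Pu=0$, $P'v=0$ of the form \eqref{P}, with scalar blocks. Their roots are close to those of $C$ in $C^2$, and their zeroth order terms are bounded in $C^1$. Moreover
\[
\|p-p'\|_{C^1}+\|R_1-R_2\|_{C^1}\leq K\|f\|_{C^1}.
\]
Let $\mc L$ be the operator \eqref{L} of this pair. If $A_2$ is replaced by $A_1$, then \eqref{leib} shows that $\mc L(R_1^{-1}FR_1)=\mc L_{A_1}F$. This replacement changes only the coefficient $Q'$ in $\mc L$, by $O(\|f\|_{C^1})$. So for the actual pair
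\[
\|\mc L(R_1^{-1}FR_1)\|_{L^\infty}\leq K\|f\|_{C^1}\|F\|_{C^2}.
\]

Suppose $f\neq0$. Apply Proposition \ref{dens} to a multiple of $R_1^{-1}FR_1$, with $\delta=K\|f\|_{C^1}$. Since $WV^t=R_1uv^tR_2^{-1}$, we obtain solutions $W_j,V_j$ of \eqref{WV} with
\[
\Big\|F-\sum_jW_jV_j^t\Big\|_{L^2}\leq K\|f\|_{C^1}\|F\|_{C^2}.
\]
By Lemma \ref{ident} and \eqref{test},
\[
\|f\|_{L^2}^2=\int_\Omega\tr\Big(f\Big(F-\sum_jW_jV_j^t\Big)\Big)\leq K\|f\|_{L^2}\|f\|_{C^1}\|F\|_{C^2}.
\]
Sobolev embedding and interpolation now give
\[
\|f\|_{L^2}\leq K\|f\|_{H^3}\|f\|_{H^4}\leq K\|f\|_{L^2}\|f\|_{H^7}\leq K\eps\|f\|_{L^2},
\]
which is impossible for small $\eps$.
\end{proof}

\subsection{Fixing the gauge}
Let $\mathbb E=\{c\in\cc^{2m};\ c_{m+k}=\bar c_k\}$. For an $\mathbb E$-valued function $c$, define the real matrix fields
\[
B=\sum_kc_k\Pi_k,\qquad\mc Mc=\pl_2B-A\,\pl_1B+B\,\pl_1A .
\]
If $c$ vanishes on $\pl\Omega$, integration by parts gives $\int_\Omega\tr(F\mc Mc)=-\int_\Omega\sum_kc_k(\mc L_AF)_k$. So the formal adjoint of $\mc M$ is $\mc M^*f=-\overline{\mc L_A(f^t)}$.

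\begin{proof}[Proof of Theorem \ref{main}\,(ii)]
For small $c\in(H^8\cap H^1_0)(\Omega,\mathbb E)$, the equations $z_k\circ\phi_k=z_k+c_k\pl_1z_k$ define diffeomorphisms $\phi_k$ of $\Ob$ which are the identity on $\pl\Omega$. Write $Z(c)=Z^\phi$ and $A(c)=A_\phi$. Since the $\hat r_k$ are holomorphic, $c\mapsto A(c)$ is a smooth map into $H^7$.

Its derivative $\dot A$ at $0$ in the direction $c$ is $\mc Mc$. To see this, let $w$ be a solution on $U$. The derivative of $\hat w\circ Z(c)$ is
\[
\dot w=\sum_kc_k(\pl_1z_k)\psi_kr_k=B\,\pl_1w .
\]
Differentiate the equation satisfied by $\hat w\circ Z(c)$, and use $AB=BA$ and $\pl_2\pl_1w=\pl_1(A\pl_1w)$. This gives
\[
\dot A\,\pl_1w=(\pl_2-A\pl_1)(B\,\pl_1w)=(\mc Mc)\,\pl_1w .
\]
At each point the vectors $\pl_1w$ span $\cc^{2m}$, by the Cauchy--Kovalevskaya theorem and the Runge property. So $\dot A=\mc Mc$.

The operator $c\mapsto(\tr\Pi_k\mc Mc)_k$ has the form \eqref{P}. By Lemma \ref{solv}, $\|c\|_{H^1}\leq K\|\mc Mc\|_{L^2}$ on $H^1_0$. The Lax--Milgram lemma and elliptic regularity show that $\mc M^*\mc M:H^8\cap H^1_0\to H^6$ is an isomorphism.

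Consider the smooth map
\[
(\widetilde A,c)\longmapsto\overline{\mc L_{\widetilde A}\big((\widetilde A-A(c))^t\big)}\in H^6(\Omega,\mathbb E),
\]
defined for real $\widetilde A$ near $A$ in $H^7$ and small $c$. It vanishes at $(A,0)$, where its derivative in $c$ is $\mc M^*\mc M$. By the implicit function theorem it has a zero $c=c(\widetilde A)$, which tends to $0$ as $\widetilde A\to A$.

Let $\widetilde A$ correspond to $\widetilde C$, let $\phi$ correspond to $c(\widetilde A)$, and put $f=\widetilde A-A_\phi$. By part (i), $\Lambda_{\widetilde C}=\Lambda_{C_\phi}$. By the choice of $c$, the function $F=f^t$ satisfies \eqref{test} with $A_1=\widetilde A$. Proposition \ref{key} gives $\widetilde C=C_\phi$.
\end{proof}

\subsection{The case of elasticity}
\begin{proof}[Proof of Theorem \ref{elast}]
The rotation $w^0=(-x_2,x_1,0,0)$ solves \eqref{stroh} for every elasticity tensor. Hence $f=A_1-A_2$ annihilates $e=\pl_1w^0=(0,1,0,0)$.

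We claim that $\Pi_ke\neq0$ for each $k$. Let $r=(a,b)\in\cc^2\times\cc^2$ be an eigenvector for the root $p=p_k$ at some point. Eigenvectors for different roots are $J$-orthogonal, so $\Pi_ke=0$ would give $b_2=r\cdot Je=0$. The eigenvalue equation says that the stress $\sigma=C(a\otimes(1,p))$ has columns $pb$ and $-b$. Since $\sigma$ is symmetric, $b_1=-pb_2=0$, and so $\sigma=0$. Then the symmetric part of $a\otimes(1,p)$ vanishes, which forces $a=0$. This contradiction proves the claim.

Thus the vectors $\Pi_ke$ form a basis, both for $A$ and for $A_1$. We seek $F=f^t+es^t$ with a $\cc^4$-valued function $s$. Since $fe=0$, we have $\tr(fF)=|f|^2$ for any $s$. In terms of the unknowns $s\cdot\Pi_ke$, the operator $s\mapsto\mc L_A(es^t)$ has the form \eqref{P}. By Lemma \ref{solv} it has a bounded right inverse $H^3\to H^4$. By perturbation, so does $s\mapsto\mc L_{A_1}(es^t)$, with a bound uniform for $A_1$ near $A$ in $H^7$.

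We can therefore solve $\mc L_{A_1}(es^t)=-\mc L_{A_1}(f^t)$ with $\|s\|_{H^4}\leq K\|f\|_{H^4}$. Then \eqref{test} holds, and Proposition \ref{key} applies.
\end{proof}

\section{Invisible elastic inclusions}\label{sec5}

In this section $z=x_1+ix_2$, $\pl=\pl_z$ and $\bar\pl=\pl_{\bar z}$, and a displacement is written $u=u_1+iu_2$. Given $\kappa,\mu>0$, put
\[
t=\frac{\mu^2}{\kappa+2\mu},\qquad s=\mu-t,\qquad k=-\frac{\kappa}{\kappa+2\mu}.
\]
For $\nu\in L^\infty(\Omega,\cc)$ with $\|\nu\|_\infty<1$, define $C^\nu$ by
\begin{equation}\label{Cnu}
\tfrac14\,C^\nu\nabla u\cdot\nabla u=\kappa(\re\p l u)^2+t|\bar\pl u|^2+s\,\frac{\big|\bar\pl u-\nu\,\overline{\bar\pl u}\big|^2}{1-|\nu|^2}.
\end{equation}
Here $\re\pl u$ and $\bar\pl u$ represent the trace and the trace-free part of the strain. So $C^\nu$ is an elasticity tensor, and $C^0$ is the homogeneous isotropic one with moduli $\kappa,\mu$. Different $\nu$ give different tensors.

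\begin{prop}\label{invis2}
Suppose that $\nu$ vanishes outside a disc $\mathbb D=\{r<R\}\subset\Omega$, and that its Fourier series in $\theta$ contains only the modes $e^{ij\theta}$ with $j\geq4$. Then $\Lambda_{C^\nu}=\Lambda_{C^0}$.
\end{prop}
\begin{proof}
\emph{A complex-linear system.} Consider the symmetric real-linear map of $\cc$
\[
T_\nu b=\frac{(1+|\nu|^2)b-2\nu\bar b}{1-|\nu|^2}.
\]
It satisfies $T_\nu(\bar\xi+\nu\xi)=\bar\xi-\nu\xi$, and its quadratic form is $|b-\nu\bar b|^2/(1-|\nu|^2)$. The map $sT_k$ multiplies real parts by $\kappa+t$ and imaginary parts by $t$. Let
\[
\mc J(u,\chi)=\re\int_\Omega\big(\pl u\,\overline{\pl\chi}-\bar\pl u\,\overline{\bar\pl\chi}\big).
\]
This is the polarization of $\int_\Omega\det\nabla u$, so it depends only on the boundary values of $u$ and $\chi$. By \eqref{Cnu},
\begin{equation}\label{weak}
\tfrac14\int_\Omega C^\nu\nabla u\cdot\nabla\chi=s\re\int_\Omega\big(T_k\pl u\;\overline{\pl\chi}+T_\nu\bar\pl u\;\overline{\bar\pl\chi}\big)-t\,\mc J(u,\chi).
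\end{equation}
Suppose that $f,g\in H^1(\Omega,\cc)$ solve
\begin{equation}\label{KM}
\bar\pl f=\nu\,\pl g,\qquad\bar\pl g=k\,\pl f .
\end{equation}
For $u=f+\bar g$ and $h=f-\bar g$, these equations are equivalent to $\pl h=T_k\pl u$ and $\bar\pl h=-T_\nu\bar\pl u$. The right side of \eqref{weak} is then $\mc J(sh-tu,\chi)$. So $u$ solves the elasticity system, and its Cauchy data are determined by the boundary values of $f$ and $g$, in a way that does not involve $\nu$. Conversely, if $u$ is a solution, \eqref{weak} shows that $T_k\pl u\,dz-T_\nu\bar\pl u\,d\bar z$ is closed. A primitive $h$ then gives a solution of \eqref{KM}.

It remains to show that each solution $(f_0,g_0)$ of \eqref{KM} for $\nu=0$ has the boundary values of a solution for the given $\nu$.

\emph{A correction supported in the disc.} Let $L^2_j$ be the closed subspace of $L^2(\cc)$ of functions which vanish outside $\mathbb D$ and contain only angular modes $\geq j$. The functions $f_0$ and $g_0-k\bar zf_0'$ are holomorphic. Hence $1_{\mathbb D}\,\pl g_0\in L^2_{-1}$, and $\nu\,\pl g_0\in L^2_3$.

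Let $\bar\pl^{-1}$ be the Cauchy transform, and $S=\pl\bar\pl^{-1}$ the Beurling transform, which is an isometry of $L^2(\cc)$. If $\omega\in L^2_1$, then $\int\omega z^n=0$ for all $n\geq0$. Thus $\bar\pl^{-1}\omega$ vanishes outside $\mathbb D$ and belongs to $H^1_0(\mathbb D)$. Since $S$ lowers each angular mode by two, it maps $L^2_j$ to $L^2_{j-2}$ for $j\geq1$. Therefore $k\nu S^2$ is a strict contraction of $L^2_3$, and there is $\omega\in L^2_3$ with
\[
\omega=\nu\,(\pl g_0+kS^2\omega).
\]
The functions $f=f_0+\bar\pl^{-1}\omega$ and $g=g_0+k\,\bar\pl^{-1}S\omega$ solve \eqref{KM}. As $\omega$ and $S\omega$ lie in $L^2_1$, they have the boundary values of $f_0$ and $g_0$.
\end{proof}

With $\Omega=\mathbb D$ and $\nu$ a small multiple of $z^4$, we obtain real-analytic counterexamples.

\begin{proof}[Proof of Theorem \ref{invis}]
Relation \eqref{LC} is equivalent to $t=\mu_1\mu_2/(\kappa+\mu_1+\mu_2)$. Hence $\mu_1,\mu_2>t$ and
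\[
(\mu_1-t)(\mu_2-t)=t(\kappa+t)=s^2 .
\]
As $\mu_1$ and $\mu_2$ are bounded, there is a real function $n(r)$, with $\|n\|_\infty<1$ and $n=0$ for $r\geq R$, such that
\[
\mu_1=t+s\,\frac{1-n}{1+n},\qquad\mu_2=t+s\,\frac{1+n}{1-n}.
\]
We have $2\re\pl u=e_{rr}+e_{\theta\theta}$ and $2e^{-2i\theta}\bar\pl u=e_{rr}-e_{\theta\theta}+2ie_{r\theta}$. So the tensor in the theorem is $C^\nu$ with $\nu=n(r)e^{4i\theta}$, and Proposition \ref{invis2} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dich}]
For simple roots, use Lemma \ref{weight} and Theorem \ref{elast}. Suppose now that the roots are double. Let $\mc S(\sigma)=C^{-1}\sigma\cdot\sigma$ on symmetric matrices, and put $\zeta=(1,p)$ and $\xi=(-p,1)$. A symmetric matrix annihilates $\zeta$ if and only if it is a multiple of $\xi\otimes\xi$. It is the symmetric part of some $a\otimes\zeta$ if and only if its product with $\xi\otimes\xi$ is zero. Hence $p$ is a root exactly when $\mc S(\xi\otimes\xi)=0$. The positive quartic form $\xi\mapsto\mc S(\xi\otimes\xi)$ is therefore the square of a definite quadratic form.

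For an invertible matrix $L$, the substitution $u\mapsto L^tu(L\,\cdot)$ preserves the class of elasticity tensors and the equality of Dirichlet-to-Neumann maps. It acts on the quartic by a linear change of $\xi$ and a positive factor, so we may assume that $\mc S(\xi\otimes\xi)=c|\xi|^4$. The quadratic form $\mc S(\sigma)-c(\tr\sigma)^2$ then vanishes on matrices of rank one, so it is a multiple of $\det\sigma$. Thus $C$ is isotropic. Theorem \ref{invis}, applied in a small disc, gives tensors different from $C$, arbitrarily close to it in $C^\infty$, with the same Dirichlet-to-Neumann map.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGTU} P. Albin, C. Guillarmou, L. Tzou, G. Uhlmann, \emph{Inverse boundary problems for systems in two dimensions}, Ann. Henri Poincar\'e \textbf{14} (2013), 1551--1571.

\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

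\bibitem{ALP} K. Astala, M. Lassas, L. P\"aiv\"arinta, \emph{Calder\'on's inverse problem for anisotropic conductivity in the plane}, Comm. Partial Differential Equations \textbf{30} (2005), 207--224.

\bibitem{AP} K. Astala, L. P\"aiv\"arinta, \emph{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math. \textbf{163} (2006), 265--299.

\bibitem{Bu} A.L. Bukhgeim, \emph{Recovering a potential from Cauchy data in the two-dimensional case}, J. Inverse Ill-Posed Probl. \textbf{16} (2008), 19--33.

\bibitem{CDS} C. Croke, N. Dairbekov, V. Sharafutdinov, \emph{Local boundary rigidity of a compact Riemannian manifold with curvature bounded above}, Trans. Amer. Math. Soc. \textbf{352} (2000), 3937--3956.

\bibitem{CIM} E. Curtis, D. Ingerman, J. Morrow, \emph{Circular planar graphs and resistor networks}, Linear Algebra Appl. \textbf{283} (1998), 115--150.

\bibitem{Da} G. Darboux, \emph{Le\c{c}ons sur les syst\`emes orthogonaux et les coordonn\'ees curvilignes}, Gauthier-Villars, 1910.

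\bibitem{DD} H. Diao, U. Durdiev, \emph{Unique determination of the Lam\'e parameters in three dimensions}, arXiv:2610.14741.

\bibitem{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem{HW} L. H\"ormander, J. Wermer, \emph{Uniform approximation on compact sets in $\cc^n$}, Math. Scand. \textbf{23} (1968), 5--21.

\bibitem{Ik} M. Ikehata, \emph{The linearization of the Dirichlet to Neumann map in anisotropic plate theory}, Inverse Problems \textbf{11} (1995), 165--181.

\bibitem{IY1} O. Imanuvilov, M. Yamamoto, \emph{Inverse problem by Cauchy data on an arbitrary sub-boundary for systems of elliptic equations}, Inverse Problems \textbf{28} (2012), 095015.

\bibitem{IY2} O. Imanuvilov, M. Yamamoto, \emph{Global uniqueness in inverse boundary value problems for the Navier--Stokes equations and Lam\'e system in two dimensions}, Inverse Problems \textbf{31} (2015), 035004.

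\bibitem{Ke} W.S. Kendall, \emph{Probability, convexity, and harmonic maps with small image I}, Proc. London Math. Soc. \textbf{61} (1990), 371--406.

\bibitem{LuCh} K.A. Lurie, A.V. Cherkaev, \emph{G-closure of some particular sets of admissible material characteristics for the problem of bending of thin elastic plates}, J. Optim. Theory Appl. \textbf{42} (1984), 305--316.

\bibitem{Ma} B. Malgrange, \emph{Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution}, Ann. Inst. Fourier \textbf{6} (1956), 271--355.

\bibitem{MN} C.B. Morrey, L. Nirenberg, \emph{On the analyticity of the solutions of linear elliptic systems of partial differential equations}, Comm. Pure Appl. Math. \textbf{10} (1957), 271--290.

\bibitem{MS} S. Mu\~noz-Thon, P. Stefanov, \emph{Local rigidity of conformally Euclidean metrics for the anisotropic Calder\'on problem}, arXiv:2609.13400.

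\bibitem{Nach} A. Nachman, \emph{Global uniqueness for a two-dimensional inverse boundary value problem}, Ann. of Math. \textbf{143} (1996), 71--96.

\bibitem{NA} A. Nachman, M. Ablowitz, \emph{Multidimensional inverse scattering for first-order systems}, Stud. Appl. Math. \textbf{71} (1984), 251--262.

\bibitem{NT} G. Nakamura, K. Tanuma, \emph{A nonuniqueness theorem for an inverse boundary value problem in elasticity}, SIAM J. Appl. Math. \textbf{56} (1996), 602--610.

\bibitem{NU} G. Nakamura, G. Uhlmann, \emph{Identification of Lam\'e parameters by boundary measurements}, Amer. J. Math. \textbf{115} (1993), 1161--1187.

\bibitem{NoSa} R.G. Novikov, M. Santacesaria, \emph{Global uniqueness and reconstruction for the multi-channel Gel'fand--Calder\'on inverse problem in two dimensions}, arXiv:1012.4667.

\bibitem{OA1} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 2026, github.com/openai/math.

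\bibitem{OA2} OpenAI, \emph{Global uniqueness for the smooth isotropic elasticity inverse problem}, preprint, 2026, github.com/openai/math.

\bibitem{SU} P. Stefanov, G. Uhlmann, \emph{Linearizing non-linear inverse problems and an application to inverse backscattering}, J. Funct. Anal. \textbf{256} (2009), 2842--2866.

\bibitem{St} A.N. Stroh, \emph{Steady state problems in anisotropic elasticity}, J. Math. and Phys. \textbf{41} (1962), 77--103.

\bibitem{Syl} J. Sylvester, \emph{An anisotropic inverse boundary value problem}, Comm. Pure Appl. Math. \textbf{43} (1990), 201--232.

\bibitem{Ts} S.P. Tsarev, \emph{The geometry of Hamiltonian systems of hydrodynamic type. The generalized hodograph method}, Math. USSR-Izv. \textbf{37} (1991), 397--419.

\end{thebibliography}
\end{document}
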